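\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{Fact}[thm]{Fact}
\newtheorem{Definition}[thm]{Definition}
\newtheorem{Lemma}[thm]{Lemma}
\newtheorem{Corollary}[thm]{Corollary}
\newtheorem{Question}{Question}
\newtheorem*{Theorem*}{Theorem}

\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\GCH}{\mathsf{GCH}}
\newcommand{\PD}{\mathsf{PD}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\forceP}{\mathbb{P}}
\newcommand{\Law}{\mathcal{L}}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The prewellordering pattern of projective determinacy\\ without large cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $L$ has a cardinal preserving generic extension in which $\Pi^1_{2n+1}$ and $\Sigma^1_{2n+2}$ have the prewellordering property for every $n$. Hence the alternating pattern of prewellordering, reduction and separation which follows from projective determinacy has no large cardinal strength. The proof combines coding into an independent sequence of Suslin trees with a method for hiding the codes used at one projective level from all lower levels.
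\end{abstract}

\section{Introduction}

Which projective classes have the reduction and separation properties is one of the oldest questions of descriptive set theory. The usual route to both is the prewellordering property, which $\ZFC$ proves for $\Pi^1_1$ and $\Sigma^1_2$. For the higher levels there are two classical answers. By work of J.~Addison \cite{Add}, in $L$ the property stays on the $\Sigma$-side from the second level on. Addison and Y.~Moschovakis \cite{AM} and, independently, D.~A.~Martin \cite{Mar} proved the First Periodicity Theorem, by which it alternates under projective determinacy ($\PD$):
\[ \Pi^1_1,\quad \Sigma^1_2,\quad \Pi^1_3,\quad \Sigma^1_4,\quad \Pi^1_5,\quad \dots \]
Finite parts of this pattern hold in the canonical inner models $M_n$ with finitely many Woodin cardinals \cite{Steel}. This leaves the question whether the pattern itself has large cardinal strength. We prove that it has none.

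\begin{Theorem*}
There is a cardinal preserving generic extension of $L$ in which $\Pi^1_{2n+1}$ and $\Sigma^1_{2n+2}$, lightface and boldface, have the prewellordering property for every $n\in\omega$.
\end{Theorem*}

Our point of departure is the method by which S.~Hoffelner \cite{H0} made the nonstationary ideal $\Delta_1$-definable. One first forces a ground model which carries a definable, independent sequence of Suslin trees. A second, ccc iteration writes information into the trees, and their independence ensures that nothing unintended gets written. A property whose natural definition is universal thereby acquires an existential one.

Hoffelner later brought this method to the projective hierarchy. Over $L$ he forced $\Sigma^1_3$-separation \cite{H1}, $\Pi^1_3$-reduction \cite{H2} and $\Pi^1_3$-uniformization, and he lifted the last result to higher levels by forcing over $M_n$ \cite{H3}. The closest result to ours is the recent \cite{H5}, which obtains $\Sigma$-separation globally, and $\Pi$-uniformization at a fixed level, in extensions of $L$. We know of no earlier construction without large cardinals which gives the alternating pattern even up to $\Pi^1_5$. On the other hand, we obtain norms and not uniformizing functions.

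The difficulty with several levels is that they interfere. The codes needed for $\Pi^1_5$ depend on the $\Sigma^1_4$-theory of the final model. They are in turn built from codes of the third level, which may change that theory. We break this circle by giving potential witnesses ordinal \emph{lifetimes}, arranged so that the lower levels cannot distinguish a permanent witness from one that lives very long.

Several ingredients are borrowed. The coding in Section~\ref{first} is a variant of the one in \cite{H2,H3,H5}, and the transfinite thinning out of a class of permitted forcings also comes from \cite{H2,H3}. Our norms imitate the stage comparison norms of inductive definitions \cite{MosInd}. Making lower level truth insensitive to higher level coding is an idea of L.~Harrington \cite{Har}, developed with Jensen forcing by V.~Kanovei and V.~Lyubetsky \cite{KL}. Raising the complexity of a predicate by generic witnesses resembles D.~Marker's extensions \cite{Marker} and the copying construction of \cite{H6}. Our satisfaction relation is a form of Robinson's model theoretic forcing. The lifetimes, and the way they are interleaved with the ranks, are new.

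\section{Preliminaries}

Reals are elements of $2^\omega$, identified with subsets of $\omega$. We fix a recursive coding $\la\cdot\ra$ of finite tuples of reals and integers by reals. Throughout, $\omega_k$ denotes the $k$-th uncountable cardinal of $L$.

\subsection{Norms}

\begin{Definition}
A pointclass $\Gamma$ has the prewellordering property if for every $P\in\Gamma$ there is a map $\rho$ from $P$ to the ordinals such that, with $\rho(x)=\infty$ for $x\notin P$, both relations
\[ x\in P\wedge\rho(x)\le\rho(y)\qquad\text{and}\qquad x\in P\wedge\rho(x)<\rho(y) \]
belong to $\Gamma$.
\end{Definition}

The following can be found in \cite[Section 4B]{Mos}.

\begin{Fact}\label{norms}
$\Pi^1_1$ has the prewellordering property. If $\Pi^1_n$ has it, then so does $\Sigma^1_{n+1}$. If one of $\Sigma^1_n,\Pi^1_n$ has it, then this class has reduction but not separation, and its dual has separation but not reduction. The same holds for the boldface classes.
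\end{Fact}

\subsection{Independent Suslin trees}

A sequence of Suslin trees is \emph{independent} if every product of finitely many distinct members is Suslin. Its finite support product is then ccc. We use two standard facts. Countably closed forcing preserves Suslin trees, and a ccc forcing $\forceP$ preserves a Suslin tree $S$ if and only if $S\times\forceP$ is ccc.

\begin{Fact}[see \cite{Zak} and {\cite[Section 2]{H4}}]\label{trees}
In $L$ there is an independent sequence $(S_{\gamma,k,i}:\gamma<\omega_1,\ k<\omega,\ i<2)$ of normal Suslin trees such that the function sending $(\gamma,k,i,\xi)$ to the first $\xi$ levels of $S_{\gamma,k,i}$ is $\Sigma_1$-definable over $L_{\omega_1}$.
\end{Fact}

This is Jensen's construction, carried out for all trees at once. At a limit level one seals the antichain in a finite product which the canonical $\diamondsuit$-sequence guesses. Every choice is that of a $<_L$-least countable object, which gives the definability.

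\subsection{Almost disjoint coding}\label{ad}

Let $D_\xi\subseteq\omega$ be the set of codes of initial segments of the $\xi$-th real of $L$, and let $\E=2^{<\omega}\times[\omega_1]^{<\omega}$. For $Y\subseteq\omega_1$, the forcing $\A(Y)$ of Jensen and Solovay \cite{JS} is $\E$ with the following order: $(t,F')\le(s,F)$ if $t\supseteq s$, $F'\supseteq F$, and $t(m)=0$ whenever $m\in\operatorname{dom}t\setminus\operatorname{dom}s$ lies in $D_\xi$ for some $\xi\in F\cap Y$. It is $\sigma$-centered, and its generic real $r$ satisfies
\[ \xi\in Y\iff r\cap D_\xi\text{ is finite}. \]
We write $\A(Y)\res e$ for the cone below $e\in\E$. Note that $\A(\emptyset)$ is equivalent to Cohen forcing.

In a finite support iteration of such cones we only use the dense set of conditions which are finite functions into $\E$. By induction on the length, the resulting poset is determined by the names for the sets $Y$ and the conditions $e$. In particular it does not change when we pass to a larger model. Restricting such an iteration below a condition gives an iteration of the same kind.

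\section{Towards a proof of the main theorem}

By Fact~\ref{norms} it is enough to prove the following.

\begin{thm}\label{main}
There is a generic extension $M$ of $L$, by a forcing of size $\aleph_1$ which preserves cardinals and $\GCH$, in which $\Pi^1_n$ and $\boldsymbol{\Pi}^1_n$ have the prewellordering property for every odd $n\ge3$.
\end{thm}

\begin{Corollary}
If $\ZFC$ is consistent, then so is $\ZFC$ together with the statement that prewellordering, reduction and separation hold for exactly the same projective classes as under $\PD$.
\end{Corollary}

The proof has two steps. In the first we prepare a ground model $W_0$ and a $\Sigma^1_3$ formula $C_3$. We can force $C_3$ to hold of any chosen real without making it true of any other. From $C_3$ we obtain $\Sigma^1_n$ formulas $C_n$ for all odd $n\geq 3$. In the second step we decide of which reals $C_n$ should hold, so that $\neg C_n$ compares $\Pi^1_n$ statements according to a norm. An iteration of length $\omega_1$ then carries out these decisions.

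\subsection{The first step}\label{first}

\subsubsection{The ground model and the code}

Let $\B$ be the finite support product of the trees from Fact~\ref{trees}. Let $B=(b_{\gamma,k,i})$ be a generic sequence of branches over $L$, and put $W_0=L[B]$. Every tree now has a branch, so information will be carried by the branches that a single real can construct.

Let $\C=(2^{<\omega_1})^L$, ordered by extension. An \emph{area} is an $A\in2^{\omega_1}$ whose proper initial segments lie in $\C$. Fix a bijection in $L$ between $\C$ and $\omega_1$, and let $h(A)\subseteq\omega_1$ be the image of the set of these initial segments. Then $h(A)$ is unbounded, and $h(A)\cap h(A')$ is countable for $A\ne A'$.

For a real $r$ let $y_\xi(r)=\{j<\omega: r\cap D_{\omega\cdot\xi+j}\text{ is finite}\}$.

\begin{Definition}
A real $r$ \emph{certifies} a real $z$ if for each $\xi<\omega_1$ the real $y_\xi(r)$ codes a pair $(\gamma_\xi,t_\xi)$ such that
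\begin{enumerate}
\item $\xi\le\gamma_\xi<\omega_1$ and $t_\xi$ is a function on $(\xi+1)\times\omega$;
\item $t_\xi(\eta,k)$ lies on level $\xi$ of $S_{\gamma_\eta,k,z(k)}$;
\item $t_\xi(\eta,k)$ is below $t_{\xi'}(\eta,k)$ whenever $\eta\le\xi<\xi'$.
\end{enumerate}
\end{Definition}

In models which preserve $\omega_1$ this is a $\Pi_1$ statement over the hereditarily countable sets, by Fact~\ref{trees}. So it is expressed by a $\Pi^1_2$ formula. We define
\[ C_3(z)\iff\exists r\ (r\text{ certifies }z),\qquad C_{n+2}(z)\iff\exists a\,\forall b\ C_n(\la0,z,a,b\ra). \]
Thus $C_n$ is a $\Sigma^1_n$ formula for every odd $n\ge3$.

Given a real $z$ and an area $A$, we say that $(z,A)$ \emph{uses} the branches $b_{\gamma,k,z(k)}$ with $\gamma\in h(A)$ and $k<\omega$. Let $\gamma_\xi$ be the $\xi$-th element of $h(A)$, and let $t_\xi(\eta,k)$ be the node of $b_{\gamma_\eta,k,z(k)}$ on level $\xi$. Let $y_\xi$ be the first real coding $(\gamma_\xi,t_\xi)$ in the order of constructibility relative to $z$, $A$ and the sequence of branches used. Put
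\[ Y(z,A)=\{\omega\cdot\xi+j:\xi<\omega_1,\ j\in y_\xi\}. \]
A generic real for $\A(Y(z,A))$ certifies $z$.

\subsubsection{Blocks}

\begin{Definition}
Let $N\supseteq W_0$ be a model which preserves $\omega_1$. A \emph{block} in $N$ is a forcing $\C*\dot\forceP$, where $\dot\forceP$ names a finite support iteration of countable length. Writing $c$ for the $\C$-generic, we require that each factor is forced to be
\begin{enumerate}
\item trivial, or
\item of the form $\A(\emptyset)\res e$, or
\item of the form $\A(Y(z,A))\res e$, where $z$ is a real of the current model and $A\in L[c]\setminus L$ is an area which no earlier factor has used.
\end{enumerate}
In the last case the block \emph{codes} $z$. Which case occurs may depend on the preceding part of the generic. A model is \emph{small} if it is $W_0$ or an extension of $W_0$ by a block.
\end{Definition}

\begin{Lemma}\label{blocks}
Let $N$ be small.
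\begin{enumerate}
\item $N$ has the cardinals of $L$ and satisfies $\GCH$. The forcing $\C$ adds no $\omega$-sequences to $N$, and blocks in $N$ have dense subsets of size $\aleph_1$.
\item Two successive blocks are equivalent to a single block which codes the same reals.
\item A block in $N$ is still a block in any extension of $N$ by a block.
\end{enumerate}
\end{Lemma}

\begin{proof}
$\B$ remains ccc after countably closed forcing. So $N$ is an extension of $L$, or of some $L[c]$, by a ccc forcing of size $\aleph_1$. Together with Easton's lemma this gives (1).

For (2), the second copy of $\C$ is a forcing from $L$ and can be moved to the front, and $\C\times\C$ is equivalent to $\C$. The first iteration is ccc, so the length of the second is bounded by a fixed countable ordinal, up to which we pad it with trivial factors. The areas of the two blocks are distinct by mutual genericity.

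Item (3) follows from the remark at the end of Section~\ref{ad}.
\end{proof}

The independence of the trees rules out unintended codes.

\begin{Lemma}\label{exact}
If $N$ is an extension of $W_0$ by a block, then $N\models C_3(z)$ if and only if the block codes $z$.
\end{Lemma}

\begin{proof}
We have seen one direction. Suppose that $r\in N$ certifies a real $z$ which is not coded. Then $L[r,z]$ contains an unbounded set $h\subseteq\omega_1$ and cofinal branches through all $S_{\gamma,k,z(k)}$ with $\gamma\in h$ and $k<\omega$.

Write $N=L[c][B][G]$, where $G$ is generic for the iteration $\forceP$. Fix nice names for $r$, for $z$, and for the data which determine each factor: its form, the condition $e$, the area and the real to be coded. These are countably many countable subsets of $L[c]$. As $\B$ is ccc, there is $\delta<\omega_1$ such that the sequence of these names lies in $L[c][(b_{\gamma,k,i}:\gamma<\delta)]$. Increase $\delta$ so that the sets $h(A)\setminus\delta$ are pairwise disjoint for the countably many areas $A$ which are actually used.

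Pick $\gamma\in h\setminus\delta$. At most one factor has an area $A$ with $\gamma\in h(A)$, and the real it codes differs from $z$. So there is $k$ such that no factor uses $b=b_{\gamma,k,z(k)}$. Let $p\in G$ force this. Let $V'$ be obtained from $L[c]$ by adding all branches of $B$ except $b$. The tree $S=S_{\gamma,k,z(k)}$ is Suslin in $V'$, and $b$ is $S$-generic over $V'$.

The names lie in $V'$, and a set $Y(z',A)$ depends only on $z'$, $A$ and the branches used. By induction on the length, $\forceP\res p$ and the interpretation of our names below $p$ can therefore be computed in $V'$. Since $\forceP\res p$ is ccc in $V'[b]$, the product $S\times(\forceP\res p)$ is ccc in $V'$. So $S$ is Suslin in the extension of $V'$ by $G\cap(\forceP\res p)$. This extension contains $r$ and $z$, hence a cofinal branch through $S$, a contradiction.
\end{proof}

For the same reason, omitting one branch, $C_3$ holds of no real in $W_0$.

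\subsubsection{Worlds}

To compare many possible extensions, we work from now on in an extension $U$ of $W_0$ by $\operatorname{Col}(\omega,\omega_2)$. Let $N\subseteq U$ be an extension of $W_0$ by a forcing of size $\aleph_1$. By Solovay's absorption theorem (see \cite[Chapter 26]{Jech}), $U$ is an extension of $N$ by the homogeneous forcing $\operatorname{Col}(\omega,\omega_2)$. This has two consequences, which we use without further mention.
\begin{itemize}
\item Truth in $U$ of a formula with parameters in $N$ is definable in $N$.
\item For a forcing of size $\aleph_1$ in $N$, every condition belongs to an $N$-generic filter in $U$.
\end{itemize}
Words such as ``countable'' refer to the model $N$ under discussion, never to $U$. A small model $N$ is represented by the set $P(\omega_1)\cap N$.

\begin{Definition}
A \emph{world} is a triple $w=(N_w,\ell_w,R_w)$ such that
\begin{enumerate}
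\item $N_w\subseteq U$ is small;
\item $\ell_w\in N_w$ assigns to each triple $(n,z,a)$, with $n\ge3$ odd and $z,a$ reals of $N_w$, an ordinal $\le\omega_n$, called its \emph{lifetime}, and only countably many lifetimes are nonzero;
\item $R_w\in N_w$ is a countable set of quadruples $(n,z,a,b)$, with $n\ge3$ odd and $z,a,b$ reals, called \emph{refutations}.
\end{enumerate}
Lifetimes and refutations with first coordinate $n$ are the \emph{labels of level $n$}.

A world $v$ \emph{extends} $w$, written $w\le v$, if $v=w$, or if $N_v$ is an extension of $N_w$ by a block and $\ell_v,R_v$ agree with $\ell_w,R_w$ on tuples from $N_w$. The labels of $v$ on other tuples are called \emph{new}.

A real $z\in N_w$ is a \emph{$3$-mark} of $w$ if $N_w\models C_3(z)$. It is an \emph{$(n+2)$-mark} of $w$ if $\ell_w(n,z,a)=\omega_n$ for some $a$.
\end{Definition}

By Lemmas~\ref{blocks} and~\ref{exact}, the relation $\le$ is transitive, and the $3$-marks of an extension of $w$ are those of $w$ together with the reals coded by the block. A world has countably many marks, and they persist to its extensions. A mark always comes with its level.

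\begin{Lemma}[Amalgamation]\label{amal}
Let $w\le u$ and $w\le v$. Suppose that $\Phi(v)$ holds in $U$, where $\Phi$ has parameters in $N_w$. Then there are a world $v'\ge w$ with $\Phi(v')$, and a common extension of $u$ and $v'$ each of whose marks is a mark of $u$ or of $v'$.
\end{Lemma}

\begin{proof}
We may assume that $u,v\ne w$. Some condition in a block of $N_w$ forces, of a name $\dot v$, that it extends $w$, that its model is the generic extension, and that it satisfies $\Phi$ in the collapse. Take a filter $G'$ through this condition which is generic over $N_u$, and let $v'=\dot v^{G'}$.

By Lemma~\ref{blocks} and the product lemma, $N_u[G']$ is an extension by a block of both $N_u$ and $N_{v'}$. Moreover $N_u\cap N_{v'}=N_w$. So we can give $N_u[G']$ the labels of $u$ and those of $v'$, with lifetime $0$ and no refutations on all remaining tuples.
\end{proof}

Call a set $\Law$ of worlds \emph{closed} if it contains every world $v$ such that each mark of $v$ is a mark of some $w\le v$ in $\Law$.

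\begin{Lemma}[Chains]\label{chain}
Let $\Law$ be a closed set of worlds, and let $\Phi(v,x)$ be a property which passes from $v\in\Law$ to its extensions in $\Law$. Assume that both are definable in $U$ from $B$ and ordinals. Let $w\in\Law$. Then there are a cardinal preserving extension $M\subseteq U$ of $N_w$, by a forcing of size $\aleph_1$, and an increasing chain $(w_\alpha:\alpha<\omega_1)\in M$ of members of $\Law$ with $w_0=w$, such that:
\begin{enumerate}
\item every real of $M$ lies in some $N_{w_\alpha}$;
\item for limit $\lambda$, every mark of $w_\lambda$ is a mark of an earlier $w_\alpha$;
\item if $x\in M$ is a real, and every $w_\alpha$ containing $x$ has an extension $v\in\Law$ with $\Phi(v,x)$, then $\Phi(w_\alpha,x)$ holds for some $\alpha$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Force over $N_w$ with the countable support product, taken in $L$, of $\omega_1$ copies of $\C$. Let $\vec c=(c_\alpha:\alpha<\omega_1)$ be generic. We define an increasing sequence of finite support iterations $\forceP_\alpha\in N_w[\vec c\res\alpha]$ of countable length, with generic filters $G_\alpha$, such that
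\[ N_{w_\alpha}=N_w[\vec c\res\alpha][G_\alpha]. \]
By the product lemma, $c_\alpha$ is then $\C$-generic over $N_{w_\alpha}$. All choices at stage $\alpha$ are made in $N_{w_\alpha}$, using the wellorder given by a fixed wellorder of $N_w$ and the generics.

At stage $\alpha$ a bookkeeping function provides a real $x\in N_{w_\alpha}$. Suppose that $w_\alpha$ has an extension $v\in\Law$ with $\Phi(v,x)$. Forcing with $\C$ and adding no labels keeps us in $\Law$, so we may assume $v\ne w_\alpha$. Choose a block $\C*\dot\forceP$, a name $\dot v$, and a condition $(\sigma,p)$ forcing that $\dot v$ is such an extension and that its model is the generic extension. Use $\sigma^\frown c_\alpha$ as the $\C$-generic, and append $\dot\forceP\res p$ to $\forceP_\alpha$, padded as in Lemma~\ref{blocks}. Let $w_{\alpha+1}$ be the value of $\dot v$. If there is no such $v$, append nothing and add no labels.

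At a limit $\lambda$ take the direct limit, keep all earlier labels and add no others. The product of the copies of $\C$ indexed by $[\alpha,\lambda)$ is equivalent to $\C$. So the stages in this interval form a block over $N_{w_\alpha}$, and $w_\alpha\le w_\lambda$. Item (2) holds, and $w_\lambda\in\Law$ because $\Law$ is closed.

Let $M$ be the final extension. Adding $\vec c$ adds no $\omega$-sequences, and the iteration is ccc. So each real of $M$ has a countable name in $N_w$ involving boundedly many stages, which gives (1). Each $N_{w_\alpha}$ has $\aleph_1$ reals, so the usual bookkeeping considers every real of $M$ at some stage. This gives (3).
\end{proof}

\subsection{The second step}

\subsubsection{The idea}

In the final model, $C_n$ will hold exactly of the $n$-marks. We want $\la1,s,t\ra$ to remain unmarked exactly when the $\Pi^1_n$ statement $s$ is true and has rank at most that of $t$. At first we permit all $n$-marks. The statements which cannot be falsified even then receive rank $0$. This forbids some marks, so more statements cannot be falsified, and these receive rank $1$. We continue for $\omega_n$ stages.

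A real $a$ witnesses $C_{n+2}(z)$ if no tuple $\la0,z,a,b\ra$ is forbidden. A refutation $(n,z,a,b)$ will make this tuple forbidden, but only after the lifetime of $(n,z,a)$ has passed. So $a$ is a real witness exactly if its lifetime is $\omega_n$. A true $\Sigma^1_{n+1}$ statement will depend on boundedly many stages, and for its purposes a large lifetime below $\omega_n$ serves equally well.

\subsubsection{Ranks}

A \emph{statement} is a projective formula together with real parameters, coded by a real. For $k\ge3$ we take $\Sigma^1_k$ statements in the form $\exists y\,\psi(y)$ with $\psi\in\Pi^1_{k-1}$, and $\Pi^1_k$ statements to be their negations.

By recursion on odd $n$ we define sets $\Law_n$ of worlds, and a relation $w\models\chi$ for $w\in\Law_n$ and statements $\chi\in N_w$ of level at most $n+1$. A \emph{witness} for $\exists y\,\psi(y)$ in $v$ is a real $y\in N_v$ with $v\models\psi(y)$. A \emph{counterexample} to a $\Pi^1_k$ statement is a witness for its negation.

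Let $\Law_1$ be the set of all worlds. For $\psi\in\Pi^1_2$ let $w\models\psi$ mean $N_w\models\psi$.

\begin{Definition}
Let $n\ge3$ be odd. For $w\in\Law_{n-2}$ and $\beta\le\omega_n$ we define the following by recursion on $\beta$. Here $s,t$ range over the $\Pi^1_n$ statements in $N_w$.
\begin{enumerate}
\item The set $F^\beta_n(w)$ of \emph{forbidden} reals consists of
\begin{itemize}
\item all $\la0,z,a,b\ra$ with $(n,z,a,b)\in R_w$ and $\ell_w(n,z,a)<\beta$,
\item all $\la1,s,t\ra$ with $\rho_w(s)<\beta$ and $\rho_w(s)\le\rho_w(t)$,
\item all $\la2,s,t\ra$ with $\rho_w(s)<\beta$ and $\rho_w(s)<\rho_w(t)$.
\end{itemize}
\item $\Law^\beta_n$ is the set of $w\in\Law_{n-2}$ which have no $n$-mark in $F^\beta_n(w)$.
\item The \emph{rank} $\rho_w(s)$ is the least $\beta<\omega_n$ such that no extension of $w$ in $\Law_n^\beta$ contains a counterexample to $s$. If there is no such $\beta$, then $\rho_w(s)=\infty$.
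\end{enumerate}
Put $F_n(w)=F_n^{\omega_n}(w)$ and $\Law_n=\Law_n^{\omega_n}$. Let $w\in\Law_n$, and let $\chi$ be a $\Sigma^1_n$ or a $\Sigma^1_{n+1}$ statement, treating the former case first. Then $w\models\chi$ if some extension of $w$ in $\Law_n$ contains a witness for $\chi$, and $w\models\neg\chi$ otherwise.
\end{Definition}

The recursion is legitimate, since $F_n^\beta(w)$ depends only on the relations ``$\rho_w(s)\le\delta$'' for $\delta<\beta$. The sets $F_n^\beta(w)$ increase continuously with $\beta$, and so the sets $\Law_n^\beta$ decrease continuously. In particular, for $\beta<\omega_n$, we have $\rho_w(s)\le\beta$ if and only if no extension of $w$ in $\Law_n^\beta$ contains a counterexample to $s$. Finally let $\Law_\infty=\bigcap_n\Law_n$.

\begin{Lemma}[Coherence]\label{coh}
Let $n\ge3$ be odd and $\beta\le\omega_n$.
\begin{enumerate}
\item If $w\le v\in\Law_n^\beta$, then $w\in\Law_n^\beta$ and $F_n^\beta(w)=F_n^\beta(v)\cap N_w$. If also $\beta<\omega_n$ and $s\in N_w$, then $\rho_w(s)\le\beta$ if and only if $\rho_v(s)\le\beta$.
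\item Let $v\in\Law_{n-2}$. Suppose that for each $n$-mark $y$ of $v$ there is $w\le v$ in $\Law_n^\beta$ with $y\in N_w\setminus F_n^\beta(w)$. Then $v\in\Law_n^\beta$.
\item $\Law_n$ is closed.
\item If $w\le v\in\Law_n$, then $w$ and $v$ satisfy the same statements from $N_w$ of level at most $n+1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We use induction on $n$, and within it on $\beta$. For $\Law_1$, item (3) is trivial and item (4) is Shoenfield's theorem.

Assume (1) and (2) below $\beta$. We first note:
\begin{itemize}
\item[$(*)$] If $w\le v\in\Law_{n-2}$ and $v\in\Law_n^\delta$ for all $\delta<\beta$, then $w\in\Law_{n-2}$ and $F_n^\beta(w)=F_n^\beta(v)\cap N_w$.
\end{itemize}
Indeed, $w\in\Law_{n-2}$ by (1) for $n-2$, or trivially if $n=3$. The labels of $w$ and $v$ agree on $N_w$, and so do the ranks below $\beta$, by the induction hypothesis.

Let $v$ be as in (2). By (2) below $\beta$, we have $v\in\Law_n^\delta$ for all $\delta<\beta$. By $(*)$, no $n$-mark of $v$ lies in $F_n^\beta(v)$. This proves (2).

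The first sentence of (1) follows from $(*)$, as marks of $w$ are marks of $v$. For the second, an extension of $v$ is an extension of $w$. Conversely, suppose that $w$ has an extension in $\Law_n^\beta$ containing a counterexample to $s$. By Lemma~\ref{amal} it has such an extension $v'$ for which there is $u\ge v,v'$ with no marks other than those of $v$ and $v'$. Then $u\in\Law_{n-2}$ because $\Law_{n-2}$ is closed, and $u\in\Law_n^\beta$ by (2). The counterexample in $v'$ remains one in $u$, by (4) for $n-2$. This proves (1).

Item (3) follows from (3) for $n-2$ and from (2) with $\beta=\omega_n$. For (4), repeat the amalgamation argument inside $\Law_n$, first for $\Sigma^1_n$ statements and then for $\Sigma^1_{n+1}$ statements.
\end{proof}

It follows that $\Law_\infty$ is closed. We also record a direct consequence of (2), proved by induction on $n$.

\begin{Corollary}\label{newmarks}
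Let $w\in\Law_\infty$ and $w\le v$, and let $m$ be odd with $v\in\Law_m$. If for all odd $n>m$ every $n$-mark of $v$ lies in $N_w\setminus F_n(w)$, then $v\in\Law_\infty$.
\end{Corollary}

\subsubsection{Changing lifetimes}

Let $\beta\le\omega_n$. Two worlds \emph{agree up to $(n,\beta)$} if they have
\begin{itemize}
\item the same model and the same labels of levels below $n$,
\item the same values $\min(\ell(n,z,a),\beta)$, and
\item the same refutations $(n,z,a,b)$ for those $z,a$ with $\ell(n,z,a)<\beta$.
\end{itemize}

\begin{Lemma}\label{agree}
Suppose that $w\in\Law_{n-2}$ and $\tilde w$ agree up to $(n,\beta)$. Then $\tilde w\in\Law_{n-2}$, and the two worlds satisfy the same $\Pi^1_{n-1}$ statements. For $\delta\le\beta$ they have the same set $F_n^\delta$, they agree on membership in $\Law_n^\delta$, and, if $\delta<\omega_n$, they have the same statements of rank $\le\delta$. If $\beta=\omega_n$ and $w\in\Law_n$, they satisfy the same statements of levels $n$ and $n+1$.
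\end{Lemma}

\begin{proof}
Given $v\ge w$, replace its labels on tuples from $N_w$ by those of $\tilde w$. The result is an extension of $\tilde w$ which agrees with $v$ up to $(n,\beta)$. The same holds with $w$ and $\tilde w$ interchanged.

Now use induction on $n$ and $\delta$. For $n\ge5$ the two worlds agree up to $(n-2,\omega_{n-2})$, which gives the first assertion; for $n=3$ it is trivial. They have the same $n$-marks. They have the same set $F_n^\delta$, by the definition of agreement and the induction hypothesis on ranks. So they agree on membership in $\Law_n^\delta$. The assertions about ranks and satisfaction follow from the correspondence between their extensions.
\end{proof}

Next we show that the recursion closes off at $\omega_n$, although refutations take effect at unboundedly many stages.

\begin{Lemma}[Closure]\label{closure}
Let $w\in\Law_n$, and let $s\in N_w$ be a $\Pi^1_n$ statement. Then $w\models s$ if and only if $\rho_w(s)<\infty$.
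\end{Lemma}

\begin{proof}
If $\rho_w(s)=\beta<\omega_n$, then $w\models s$ because $\Law_n\subseteq\Law_n^\beta$.

Assume that $\rho_w(s)=\infty$. We may suppose that $w$ itself contains no counterexample to $s$. For each $\beta<\omega_n$ of cofinality $\omega_2$ there is $v>w$ in $\Law_n^\beta$ with a counterexample. By Lemma~\ref{agree} we may assume that all new labels of level above $n$ are trivial. We may also assume that each new lifetime of level $n$ is either below $\beta$ or equal to $\omega_n$.

Working in $N_w$, choose for each such $\beta$ a block, a nice name for the new labels, and a condition forcing that the resulting world has these properties. Blocks have size $\aleph_1$. So the name involves at most $\aleph_1$ ordinals, and the lifetimes of level $n$ below $\beta$ which it mentions are bounded below $\beta$. By Fodor's lemma there is one bound $\gamma<\omega_n$ which works for stationarily many $\beta$.

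Lifetimes of lower levels are at most $\omega_{n-2}$. Hence, representing blocks by posets on $\omega_1$, there are at most $\aleph_{n-1}^{\aleph_1}=\aleph_{n-1}$ triples of a poset, a name and a condition with bound $\gamma$. So a single triple was chosen for unboundedly many $\beta$. A generic filter for it yields an extension of $w$ which contains a counterexample to $s$ and lies in $\Law_n^\beta$ for all these $\beta$. This extension lies in $\Law_n$, so $w\models\neg s$.
\end{proof}

The following lemma separates the levels from each other.

\begin{Lemma}[Concealment]\label{conceal}
Let $w\in\Law_n$, and suppose that $w\models\chi$, where $\chi$ is a $\Sigma^1_n$ or $\Sigma^1_{n+1}$ statement. Then there is $v\ge w$ in $\Law_n$ which contains a witness for $\chi$ and has the same $m$-marks as $w$ for every $m>n$.
\end{Lemma}

\begin{proof}
Write $\chi=\exists y\,\psi(y)$. Take $u_0\ge w$ in $\Law_n$ and $y_0\in N_{u_0}$ with $u_0\models\psi(y_0)$.

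Call $s$ \emph{relevant} for a world if it has an $n$-mark of the form $\la1,s,t\ra$ or $\la2,s,t\ra$. We first find $u\ge u_0$ in $\Law_n$ which contains a counterexample to each of its relevant statements of rank $\infty$. Apply Lemma~\ref{chain} to $\Law_n$ and $u_0$, with the property ``$v$ contains a counterexample to $s$''. By Lemmas~\ref{coh} and~\ref{closure}, every statement of rank $\infty$ receives a counterexample somewhere on the resulting chain. Each world has countably many marks, and no marks appear at limits. So $u$ can be taken at a suitable countable limit stage.

Choose $\gamma<\omega_n$ above all ordinal ranks $\rho_u(s)$ of statements relevant for $u$. If $\chi$ is $\Sigma^1_{n+1}$, then $\psi(y_0)$ is a $\Pi^1_n$ statement satisfied by $u$. It has an ordinal rank by Lemma~\ref{closure}, and we choose $\gamma$ above this rank too.

Obtain $v$ from $u$ by changing the labels which are new over $w$, as follows.
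\begin{itemize}
\item Reset all new lifetimes of levels above $n$ to $0$, and delete all new refutations of these levels.
\item Whenever $\ell_u(n,z,a)=\omega_n$ is new, replace it by $\gamma$, and delete all refutations $(n,z,a,b)$.
\end{itemize}
Then $v\ge w$, and $v$ has the same $m$-marks as $w$ for $m>n$. It has the same $n$-marks as $u$, and it agrees with $u$ up to $(n,\gamma)$. By Lemma~\ref{agree}, $v\in\Law_{n-2}$, and $u$ and $v$ have the same true $\Pi^1_{n-1}$ statements and the same ranks below $\gamma$.

We show that $v\in\Law_n^\beta$ by induction on $\beta\le\omega_n$. Suppose that an $n$-mark $y$ of $v$ lies in $F_n^\beta(v)$. There are three cases.
\begin{enumerate}
\item $y=\la0,z,a,b\ra$. The refutation $(n,z,a,b)$ was not deleted, so the lifetime of $(n,z,a)$ was not changed. Hence $y\in F_n(u)$, contradicting $u\in\Law_n$.
\item $y=\la i,s,t\ra$ with $i\in\{1,2\}$ and $\rho_u(s)<\infty$. Then $\rho_v(s)=\rho_u(s)<\gamma$, and this ordinal compares with $\rho_v(t)$ as it does with $\rho_u(t)$. Again $y\in F_n(u)$.
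\item $y=\la i,s,t\ra$ with $i\in\{1,2\}$ and $\rho_u(s)=\infty$. Then $u$, and hence $v$, contains a counterexample to $s$. By the induction hypothesis $v\in\Law_n^\delta$ for all $\delta<\beta$. So $\rho_v(s)>\delta$ for all $\delta<\beta$, contradicting $y\in F_n^\beta(v)$.
\end{enumerate}
Thus $v\in\Law_n$.

If $\chi$ is $\Sigma^1_n$, then $\psi(y_0)$ is $\Pi^1_{n-1}$ and holds in $v$ because it holds in $u$. If $\chi$ is $\Sigma^1_{n+1}$, then $\psi(y_0)$ has the same ordinal rank in $v$ as in $u$, so it holds in $v$ by Lemma~\ref{closure}.
\end{proof}

\subsubsection{The final model}

\begin{Lemma}\label{tasks}
Let $w\in\Law_\infty$, and let $n\ge3$ be odd.
\begin{enumerate}
\item If $\chi$ is a $\Sigma^1_n$ or $\Sigma^1_{n+1}$ statement and $w\models\chi$, then some extension of $w$ in $\Law_\infty$ contains a witness for $\chi$.
\item If $y\in N_w\setminus F_n(w)$ is a real, then $y$ is an $n$-mark of some extension of $w$ in $\Law_\infty$.
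\item If $z,a\in N_w$ are reals, then some extension of $w$ in $\Law_\infty$ has a refutation $(n,z,a,b)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (1) use Lemma~\ref{conceal}. For (2) with $n=3$, use a block whose only factor codes $y$. For (2) with $n\ge5$, use a block which adds a Cohen real $a$, and give $(n-2,y,a)$ the lifetime $\omega_{n-2}$. For (3), add a Cohen real $b$ and the refutation $(n,z,a,b)$. In (2) and (3) we add no other labels. In all cases the extension lies in $\Law_\infty$ by Corollary~\ref{newmarks}.
\end{proof}

Let $w_0$ be the world with model $W_0$, all lifetimes $0$ and no refutations. It has no marks, so it lies in $\Law_\infty$. Apply Lemma~\ref{chain} to $\Law_\infty$ and $w_0$. Here the real $x$ codes a task of one of the three kinds in Lemma~\ref{tasks}, and $\Phi(v,x)$ says that $v$ contains the required witness, mark or refutation. We obtain a model $M$ and a chain $(w_\alpha:\alpha<\omega_1)$.

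By Lemma~\ref{coh}, satisfaction, ranks and forbidden reals do not depend on which $w_\alpha$ containing the relevant reals is used. The same is true of lifetimes. So we may write $\rho$ and $\ell$ without index, and we put $F_n=\bigcup_\alpha F_n(w_\alpha)$.

\begin{Lemma}\label{truth}
For every statement $\chi\in N_{w_\alpha}$, we have $M\models\chi$ if and only if $w_\alpha\models\chi$.
\end{Lemma}

\begin{proof}
We use induction on the level of $\chi$. For $\Pi^1_2$ statements this is Shoenfield's theorem, and negations are immediate. Let $\chi=\exists y\,\psi(y)$.

If $M\models\psi(y)$, then $y\in N_{w_\beta}$ for some $\beta\ge\alpha$, and $w_\beta\models\psi(y)$ by induction. So $w_\alpha\models\chi$.

Conversely, if $w_\alpha\models\chi$, then every world on the chain which contains $\chi$ satisfies it. By Lemmas~\ref{tasks} and~\ref{chain}, some $w_\beta$ contains a witness $y$. By induction $M\models\psi(y)$.
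\end{proof}

\begin{Lemma}\label{marks}
For odd $n\ge3$ and a real $y\in M$, the following are equivalent:
\begin{enumerate}
\item $M\models C_n(y)$;
\item $y$ is an $n$-mark of some $w_\alpha$;
\item $y\notin F_n$.
\end{enumerate}
\end{Lemma}

\begin{proof}
All $w_\alpha$ lie in $\Law_n$, so (2) implies (3). Lemma~\ref{tasks}(2) and the choice of the chain give the converse.

We prove the equivalence of (1) and (2) by induction on $n$. For $n=3$ it holds because every real of $M$ lies in some $N_{w_\alpha}$ and certification is absolute. Assume it for $n$. Then $M\models\forall b\,C_n(\la0,z,a,b\ra)$ if and only if no tuple $\la0,z,a,b\ra$ lies in $F_n$. By Lemma~\ref{tasks}(3), some $w_\alpha$ has a refutation $(n,z,a,b)$. So the last condition is equivalent to $\ell(n,z,a)=\omega_n$. Hence $M\models C_{n+2}(z)$ if and only if $z$ is an $(n+2)$-mark of some $w_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
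The model $M$ is a cardinal preserving extension of $L$ by a forcing of size $\aleph_1$, and it satisfies $\GCH$.

Let $n\ge3$ be odd, and let $P=\{x:M\models\varphi(x)\}$, where $\varphi$ is a $\Pi^1_n$ formula, possibly with a real parameter. Write $s_x$ for the statement $\varphi(x)$. The map $x\mapsto s_x$ is recursive in the parameter. The map $x\mapsto\rho(s_x)$ belongs to $M$, since it is definable in $U$ from the chain.

By Lemmas~\ref{truth} and~\ref{closure}, $x\in P$ if and only if $\rho(s_x)<\infty$. By the definition of $F_n$ and Lemma~\ref{marks}, the following hold in $M$:
\begin{align*}
x\in P\wedge\rho(s_x)\le\rho(s_y)&\iff\neg C_n(\la1,s_x,s_y\ra),\\
x\in P\wedge\rho(s_x)<\rho(s_y)&\iff\neg C_n(\la2,s_x,s_y\ra).
\end{align*}
The right-hand sides are $\Pi^1_n$ in the parameter of $\varphi$. So $\Pi^1_n$ and $\boldsymbol{\Pi}^1_n$ have the prewellordering property in $M$.
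\end{proof}

Two problems are left open. Under $\PD$ the classes in our theorem also have the uniformization property. Our argument does not give this, because two extensions of a world may choose different elements from the same section, and then they cannot be amalgamated.

\begin{Question}
Is it consistent relative to $\ZFC$ that $\Pi^1_n$ has the uniformization property for all odd $n$?
\end{Question}

By Fact~\ref{norms}, the prewellordering property cannot hold on the $\Pi$-side at two consecutive levels. We do not know whether this is the only restriction.

\begin{Question}
Let $X$ be a recursive set of integers $\ge3$, no two of them consecutive. Is it consistent that the prewellordering property holds for $\Pi^1_n$ when $n\in X$, and for $\Sigma^1_n$ for all other $n\ge2$?
\end{Question}

\end{document}
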